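\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\one}{\mathbf 1}

\title{\bf Regularization by Noise for Unstable\\ Hele-Shaw and Muskat Interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we show that noise can take the place of surface tension in the existence theory of the unstable Hele-Shaw problem, also called {\it Laplacian growth}. Without noise, a classical solution exists only if the initial interface is real analytic. We add an arbitrarily small white noise in time to the normal velocity. Outside a single null set, every periodic Lipschitz graph in the plane is then the initial value of a solution with a sharp interface. This solution is of class $C^{1,\alpha}$, $\alpha<1/3$, at almost every time, and it continues as long as its slope stays bounded. It is global if the noise acts through a uniformly convex Hamiltonian, and strong noise keeps it nearly flat for any prescribed length of time. We also construct martingale solutions. The same results hold for the Rayleigh--Taylor unstable Muskat equation with equal viscosities.
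\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 60H50, 60H15; 35R25, 35R35, 76D27.

\section{Introduction}

Saffman and Taylor \cite{ST} showed that an inviscid fluid which displaces a viscous one in a Hele-Shaw cell does so in an unstable way. For a periodic front without surface tension the problem reads as follows. Let $\T=\R/\mathbb Z$. Given $\phi:\T\to\R$, let $u_\phi$ be the function which is periodic in $x$ and satisfies
\begin{equation}\label{harm}
\Delta u_\phi=0\ \text{ in }\{y>\phi(x)\},\qquad u_\phi=0\ \text{ on }\{y=\phi(x)\},\qquad u_\phi-y\ \text{ is bounded}.
\end{equation}
The front $y=f(t,x)$ moves upwards with normal velocity $|\nabla u_{f(t)}|$, that is,
\begin{equation}\label{HS}
\partial_tf=\cA_{HS}(f),\qquad \cA_{HS}(\phi)(x):=\sqrt{1+\phi'(x)^2}\;|\nabla u_\phi(x,\phi(x))|.
\end{equation}
The $k$-th Fourier mode of a perturbation of the flat front grows like $e^{2\pi|k|t}$, and the problem is ill posed in a strong sense: {\it a Lipschitz graph which is not real analytic is not the initial value of any classical solution, however short the time interval} (see \cite{DF} and Proposition \ref{nonex} below).

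The usual remedies introduce a small length, either through surface tension or through a particle size, as in diffusion limited aggregation \cite{WS} and the Hastings--Levitov models \cite{HL}. Random versions of Laplacian growth have also been sought in the physics literature, see \cite{AM,Za}. It appears to have remained open whether randomness alone, with no cutoff at small scales, can make the problem solvable for non-analytic data.

We answer this question affirmatively for a noise which is white in time and constant in space. Let $B$ be a real Brownian motion, and let the normal velocity be $|\nabla u_{f(t)}|+\sigma\dot B_t$. The equation becomes
\begin{equation}\label{main}
df=\cA(f)\,dt+H(f_x)\circ dW_t,\qquad f(0)=f_0,
\end{equation}
with $\cA=\cA_{HS}$, $H(p)=\sqrt{1+p^2}$ and $W=\sigma B$. We prove that, almost surely, \eqref{main} has a local solution for all $\sigma\ne0$ and all Lipschitz $f_0$. No smallness is assumed. For a uniformly convex Hamiltonian such as $H(p)=p^2/2$, the solution is global.

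The mechanism is nonlinear, since the linearization at the flat front does not see the noise. It can be explained heuristically as follows. In a time $\tau$ the noise alone reduces the curvature of any profile to order $\tau^{-1/2}$, while a bounded drift moves the profile by order $\tau$. Second differences of step $h$ are therefore at most of order $\tau+h^2\tau^{-1/2}$, which equals $h^{4/3}$ for the best $\tau$. This is more than the one derivative that $\cA$ loses.

The difficulty is that this computation is valid only at typical times. At a dense set of times the path is at a running extremum, the interface may have corners, and the drift may be unbounded. The estimate has to be closed across all these times. We do this with two devices. The first is a multiplicative weight $X(t)$, which charges every scale at which the path is too close to an extremum at time $t$. We show that $X$ dominates the drift and that its integral over a short interval is much smaller than the oscillation of $B$ there. The second is a chaining argument which moves backwards in time and upwards in scale. It bounds the slope at {\it every} time without using any spatial regularity of the drift.

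Let us comment on the closest earlier work. We use the pathwise viscosity solutions of Lions and Souganidis \cite{LS1,LS2}. The smoothing effect of alternating sup- and inf-convolutions is due to Lasry and Lions \cite{LL}. Gassiat and Gess \cite{GG} derived from it two-sided curvature bounds for equations with quadratic gradient noise, and Lions and Souganidis \cite{LS3} proved the bound for convex Hamiltonians in one dimension which we take as an input. In these two papers the drift is local and degenerate elliptic, or absent, so the equation is already well posed without noise. Gains of Sobolev regularity for conservation laws with a random flux were obtained in \cite{GS,CG}. On the deterministic side, the unstable Muskat problem is ill posed \cite{SCH,CoG}. Convex integration yields weak solutions from non-analytic interfaces \cite{CCF}, recently also with a viscosity jump \cite{LM}, but there the interface is replaced at once by a mixing zone. In our solutions it remains a graph.

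The plan of the paper is the following. Section 2 contains the definitions and the main results. In Section 3 we study the driving path and the weight. Section 4 gives the a priori estimates, and Section 5 the construction of solutions. In Section 6 we verify the hypotheses for the Hele-Shaw and Muskat operators.

\section{Preliminaries and Statement of the Main Results}

Let $B$ be a standard real Brownian motion on a complete probability space $(\Omega,\mathcal F,P)$. We write $\|\cdot\|$ for the supremum norm, $\Lip\phi$ for the Lipschitz constant in $x$, and $[\,\cdot\,]_\alpha$ for the H\"older seminorm. All driving paths are continuous and vanish at $0$. For $\phi\in C(\T)$ put
\[
\omega_2(\phi,h):=\sup_{|k|\le h}\|\phi(\cdot+k)-2\phi+\phi(\cdot-k)\|.
\]
We recall the classical inequality
\begin{equation}\label{zyg}
[\phi']_\alpha\le C_\alpha\sup_{0<h\le1/2}h^{-1-\alpha}\omega_2(\phi,h),\qquad 0<\alpha<1;
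\end{equation}
in particular $\phi\in C^{1,\alpha}$ when the right side is finite. We always assume the first of the following conditions on $H$.
\begin{itemize}
\item[(H1)] $H\in C^\infty(\R)$ and $H''>0$.
\item[(H2)] In addition, $\kappa\le H''\le\kappa^{-1}$ for some $\kappa\in(0,1]$.
\end{itemize}
On any compact interval, a Hamiltonian satisfying (H1) coincides with one satisfying (H2).

We first consider the equation with a given forcing,
\begin{equation}\label{forced}
dv=g(t,x)\,dt+H(v_x)\circ dW_t\quad\text{on }[0,T]\times\T,\qquad v(0)=v_0.
\end{equation}
For smooth $(v_0,g,W)$ it has a unique viscosity solution $v=\cS_H(v_0,g,W)$. The next result is a version of the Lions--Souganidis extension theorem \cite{LS1,LS2}. We include their argument because our forcing is only integrable in time.

\begin{prop}\label{ext}
The map $\cS_H$ has a unique continuous extension to $v_0\in C(\T)$, $g\in L^1(0,T;C(\T))$ and continuous $W$, with values in $C([0,T]\times\T)$. The extension is non-anticipating, has the flow property, and commutes with translations in $x$. Moreover:

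{\rm(a)} Two solutions with the same path satisfy, for $s\le t$,
\[
\|v(t)-\bar v(t)\|\le\|v(s)-\bar v(s)\|+\int_s^t\|g(r)-\bar g(r)\|\,dr.
\]

{\rm(b)} If $\Lip v_0+\int_0^T\Lip g(t)\,dt\le L$, then $\Lip v(t)\le L$, the solution depends only on the restriction of $H$ to $[-L,L]$, and
\[
\|\cS_H(v_0,g,W)-\cS_H(v_0,g,\bar W)\|\le C(H,L)\|W-\bar W\|.
\]

{\rm(c)} Suppose that $v=\cS_H(v_0,g,W)$ satisfies $\Lip v(t)\le L$ for all $t\le T$. If $\tilde H$ satisfies {\rm(H1)} and equals $H$ on $[-L-1,L+1]$, then $v=\cS_{\tilde H}(v_0,g,W)$.
\end{prop}

\begin{proof}
Let the data be smooth. Then (a) and the first two assertions of (b) follow from the comparison principle. For the last assertion of (b) we may therefore assume (H2). Let $v,\bar v$ be the two solutions, $Z=W-\bar W$, $\delta=\|Z\|>0$, and
\[
\Phi(t,z):=\sup_p\{pz-(2\delta-Z_t)H(p)\}.
\]
This function is smooth and superlinear in $z$, with $\Phi_t=\dot ZH(\Phi_z)$ and $z=(2\delta-Z_t)H'(\Phi_z)$. Let $b=\max_{|p|\le L}(|H(p)|+|H'(p)|)$, and for $\varepsilon>0$ maximize
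\[
v(t,x)-\bar v(t,y)-\Phi(t,x-y)-3\delta b\int_0^t\Lip g(r)\,dr-\varepsilon t
\]
over $[0,T]\times\R^2$. At a maximum point $|\Phi_z|\le L$, hence $|x-y|\le3\delta b$. If $t>0$ there, the viscosity inequalities give $3\delta b\Lip g(t)+\varepsilon\le g(t,x)-g(t,y)$, which is impossible. So the maximum is attained at $t=0$, where it is at most $2\delta b$. Since $\Phi(t,0)\le3\delta|\min H|$, we get $v-\bar v\le C\delta$, and (b) follows by symmetry. The estimates (a) and (b) give the extension, and all the properties stated before (c) pass to the limit.

For (c), let $\tilde v=\cS_{\tilde H}(v_0,g,W)$ and let $g_\varepsilon$ be a mollification of $g$ in $x$. Divide $[0,T]$ into intervals $[t_i,t_{i+1}]$ on which $\int\Lip g_\varepsilon\le1$. On such an interval, the solution with forcing $g_\varepsilon$ that starts from $v(t_i)$ is the same for $H$ and $\tilde H$, by (b). Comparing both $v$ and $\tilde v$ with it gives
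\[
\|v(t)-\tilde v(t)\|\le\|v(t_i)-\tilde v(t_i)\|+2\int_{t_i}^t\|g-g_\varepsilon\|\,dr,\qquad t\in[t_i,t_{i+1}].
\]
Sum over $i$ and let $\varepsilon\to0$.
\end{proof}

As is customary for nonlocal fronts without a comparison principle (cf.\ \cite{BCLM}), we define solutions by freezing the nonlocal term.

\begin{defn}\label{sol}
A function $f\in C([0,T]\times\T)$ is a {\it solution} of \eqref{main} on $[0,T]$ if

(i) $\sup_{t\le T}\Lip f(t)<\infty$, and $f(t)\in\bigcup_{\alpha>0}C^{1,\alpha}(\T)$ for almost every $t$;

(ii) $g:=\cA(f(\cdot))$ belongs to $L^1(0,T;C(\T))$, and $f=\cS_H(f_0,g,W)$.

\noindent A solution on $[0,T^*)$ is a solution on $[0,T]$ for every $T<T^*$.
\end{defn}

Thus the drift has its classical pointwise meaning at almost every time. For $W=0$, condition (ii) says that $f(t)=f_0+\int_0^t\cA(f(s))\,ds$.

The following exponents and scales are fixed for the whole paper:
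\begin{gather*}
a=1.01,\qquad \gamma=\theta=0.51,\qquad \beta=0.7,\qquad \eta=0.001,\\
h_n=2^{-a^n},\qquad q_n=h_n/h_{n+1}=h_n^{1-a},\qquad \tau_n=h_n^{2/a},\qquad n\ge0.
\end{gather*}
Note that $q_n\uparrow\infty$ and $\tau_{n+1}=h_n^2$. We call $\phi$ {\it flat at level $n$} if
\[
\omega_2(\phi,h)\le h^{1+\eta}\qquad\text{for all }h\in[h_{n+1},h_n].
\]
By \eqref{zyg}, a function which is flat at all but finitely many levels belongs to $C^{1,\eta}$. Our hypotheses on the drift involve no sign or monotonicity.
\begin{itemize}
\item[(A1)] For every $\alpha\in(0,1)$, $\cA$ is continuous from $C^{1,\alpha}(\T)$ to $C(\T)$.
\item[(A2)] There is $C_0\ge1$ with the following property. If $L\ge1$, $\Lip\phi\le L$, and $\phi$ is flat at every level outside a finite set $F$, then
\[
\|\cA(\phi)\|\le C_0L\prod_{n\in F}q_n^\gamma .
\]
\end{itemize}

\begin{thm}\label{thm1}
There is a set $\Omega_0\subset\Omega$ with $P(\Omega_0)=1$ on which the following holds for all $\cA$ satisfying {\rm(A1)--(A2)}, all $H$ satisfying {\rm(H1)}, all Lipschitz $f_0$, and all $W=\sigma B$ with $\sigma\ne0$.

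{\rm(i)} Equation \eqref{main} has a solution on an interval $[0,T^*)$ with $0<T^*\le\infty$, and $\limsup_{t\uparrow T^*}\Lip f(t)=\infty$ if $T^*<\infty$. For almost every $t<T^*$, $f(t)\in C^{1,\alpha}(\T)$ for all $\alpha<1/3$.

{\rm(ii)} Under {\rm(H2)} one can take $T^*=\infty$.

{\rm(iii)} For $T,\Lambda>0$ there is a finite $C\ge1$, depending only on $T,\Lambda,H,C_0$ and the path $B$, with the following property. If $\Lip f_0\le\Lambda$ and $|\sigma|\ge C^2$, then the solution can be chosen so that $T^*>T$ and
\[
\Lip f(t)\le C|\sigma|^{-1/2}\qquad\text{for }|\sigma|^{-1/2}<t\le T.
\]
\end{thm}

Solutions can also be found which do not anticipate the noise.

\begin{thm}\label{thm2}
Assume {\rm(A1), (A2), (H1)}, and fix a Lipschitz $f_0$ and $\sigma\neq0$. There is a filtered probability space carrying a Brownian motion $B$, a continuous adapted $C(\T)$-valued process $f$ and a stopping time $\tau>0$ such that, almost surely, $f$ solves \eqref{main} on $[0,\tau)$ with $W=\sigma B$. Under {\rm(H2)} one can take $\tau=\infty$.
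\end{thm}

The proofs occupy Sections 3--5.

\begin{rem}
(i) Since $\Omega_0$ does not depend on the data, $f_0$ and $\sigma$ in Theorem \ref{thm1} may be arbitrary functions of the whole Brownian path.

(ii) Some nonlinearity of $H$ is necessary. An affine $H$ only translates the graph, and leaves \eqref{HS} unsolvable for non-analytic data.

(iii) These are existence theorems. We do not claim uniqueness, and for $H(p)=\sqrt{1+p^2}$ we do not exclude that the slope blows up. The restriction to planar flows enters through \eqref{curv}, which is a one-dimensional result for non-quadratic $H$, and through the exponent $1/2$ in \eqref{slit}.
\end{rem}

\begin{eg}
The operator $\cA_{HS}$ satisfies (A1)--(A2). So does
\[
\cA_M(\phi)(x):=-\frac12\int_\T\frac{(\phi'(x)-\phi'(y))\sin2\pi(x-y)}{\cosh2\pi(\phi(x)-\phi(y))-\cos2\pi(x-y)}\,dy .
\]
The equation $\partial_tf=\cA_M(f)$ is the periodic Muskat equation \cite{CoG} for two fluids of equal viscosity, with the heavier fluid on top. Both claims are proved in Section 6.
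\end{eg}

\section{Some estimates on the driving path}

For a path $w$ and $s\le t$, let
\[
R(s,t):=\min\Big\{w_t-\min_{[s,t]}w,\ \max_{[s,t]}w-w_t\Big\}
\]
be the distance from $w_t$ to the boundary of the range of $w$ on $[s,t]$. It is nonincreasing in $s$. We write $|E|$ for the Lebesgue measure of $E$.

\begin{defn}
A path $w$ on $[0,\infty)$ is {\it admissible} if for every $T$ there is $K\ge1$ such that, for all $0\le s<t\le T$ and $\rho>0$,
\begin{align}
|w_t-w_s|&\le K(t-s)^{1/2-\eta},\label{W1}\\
|\{r\in[s,t]:R(s,r)\le\rho\}|&\le K\rho^{1-\eta}(t-s)^{1/2}.\label{W2}
\end{align}
We denote the smallest such integer by $K(T)$.
\end{defn}

It suffices to test rational $s,t,\rho$, so $K(T)$ is a measurable function of $w|_{[0,T]}$. Admissibility is preserved under multiplication by a nonzero constant and under the shifts $w\mapsto w_{t_0+\cdot}-w_{t_0}$.

We shall use \eqref{W2} at times which are not stopping times. It is therefore proved for all times outside one null set, by passing from moment bounds on dyadic grids to arbitrary points, as is done for iterated integrals in \cite{BBM}.

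\begin{lem}\label{BM}
There is a set $\Omega_0$ of probability one on which $w=B$ is admissible and has the following property. For almost every $t>0$ and every $\varepsilon>0$,
\begin{equation}\label{W3}
R(t-\tau,t)\ge\tau^{1/2+\varepsilon}\qquad\text{for all sufficiently small }\tau>0.
\end{equation}
\end{lem}

\begin{proof}
Fix $T$. The bound \eqref{W1} is classical. Let $O(s,t,\rho)$ be the left side of \eqref{W2}. By L\'evy's theorem, each of the two processes in the definition of $R(s,s+\cdot)$ has the law of $|B|$. The Markov property and the bound $\sup_xP(|x+B_r|\le\rho)\le\rho r^{-1/2}$ give
\[
E\Big(\int_0^\tau\one_{\{|B_r|\le\rho\}}dr\Big)^k\le k!\,(2\rho\sqrt\tau)^k,\qquad k\ge1.
\]
Hence $P\big(O(s,t,\rho)>\rho^{1-\eta}\sqrt{t-s}\big)\le C_k\rho^{\eta k}$. Take $\rho=2^{-j}$ and $\eta k>6$. By the Borel--Cantelli lemma, almost surely for all large $j$,
\[
O(s',t',2^{-j})\le2^{-j(1-\eta)}\sqrt{t'-s'}\qquad\text{for all }s'<t'\text{ in }8^{-j}\mathbb Z\cap[0,T+1].
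\]
For large $j$, also, $B$ oscillates by at most $2^{-j-1}$ on each cell of this grid.

Now let $s<t\le T$ be arbitrary, let $\rho$ be small, and choose $j$ with $2^{-j-2}<\rho\le2^{-j-1}$. If $t-s\le\rho^2$, then $O(s,t,\rho)\le t-s\le\rho\sqrt{t-s}$. Otherwise let $[s',t']$ be the smallest grid interval containing $[s,t]$. Then $t'-s'\le3(t-s)$, and $R(s',r)\le R(s,r)+2^{-j-1}$ for $r\ge s$. Thus
\[
O(s,t,\rho)\le O(s',t',2^{-j})\le(4\rho)^{1-\eta}\sqrt{3(t-s)}.
\]
For $\rho$ bounded away from zero, \eqref{W2} is trivial.

Finally, for fixed $t$ we have $P(R(t-\tau,t)\le\tau^{1/2+\varepsilon/2})\le2\tau^{\varepsilon/2}$. The Borel--Cantelli lemma along $\tau=2^{-j}$, monotonicity in $\tau$, and Fubini's theorem give \eqref{W3}.
\end{proof}

For the rest of this section and in Section 4, $w$ satisfies \eqref{W1}--\eqref{W2} on $[0,T]$ with constant $K$. Letting $\rho$ decrease to $\max_{r\in[s,s+\delta]}R(s,r)$ in \eqref{W2}, we find $c=c(K)>0$ such that
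\begin{equation}\label{rough}
\max_{r\in[s,s+\delta]}R(s,r)\ge c\,\delta^\theta\qquad\text{whenever }[s,s+\delta]\subset[0,T],\ 0<\delta\le1.
\end{equation}
This is a form of H\"older roughness in the sense of \cite{HP}.

We now define the set of bad times at level $n$ and, for $m\ge0$, the weight:
\begin{gather*}
E_n:=\{t\ge0:R((t-\tau_n)^+,t)<h_n^{1-2\eta}\},\\
F_m(t):=\{n:n<m\ \text{ or }\ t\in E_n\},\qquad X_m(t):=\prod_{n\in F_m(t)}q_n^\gamma\in[1,\infty].
\end{gather*}
The weight $X_m(t)$ is nondecreasing in $m$ and depends only on $w|_{[0,t]}$. It is finite exactly when $F_m(t)$ is finite.

\begin{prop}\label{weight}
There is $C_1=C_1(K)\ge1$ such that, for every $m\ge0$ and every interval $I\subset[0,T]$,
\begin{align}
\int_IX_m\,dt&\le C_1h_n^{-\gamma}\tau_n&&\text{if }n\ge m\text{ and }|I|\le\tau_n,\label{X1}\\
\int_IX_m\,dt&\le C_1h_m^{-\gamma}|I|^\beta&&\text{if }|I|\le1.\label{X2}
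\end{align}
\end{prop}

\begin{proof}
For $n\le k$ put
\[
Y_n^k:=\prod_{n\le j<k}(1+q_j^\gamma\one_{E_j}),\qquad
y_n^k:=\frac1{\tau_n}\sup\Big\{\int_IY_n^k\,dt:\ I\subset[0,T],\ |I|\le\tau_n\Big\}.
\]
Clearly $y_k^k\le1$. Let $n<k$, and let $I$ have left endpoint $s$ and length at most $\tau_n$. Divide $I$ into intervals $J$ of length $\tau_{n+1}$ and at most one shorter interval.

Suppose that $J$ contains a point $t\in E_n$. Since $(t-\tau_n)^+\le s$, we have $R(s,t)<h_n^{1-2\eta}$. By \eqref{W1} and $\tau_{n+1}=h_n^2$, every $r\in J$ then satisfies
\[
R(s,r)\le R(s,t)+2\osc_Jw\le(1+2K)h_n^{1-2\eta}.
\]
By \eqref{W2}, the total length of the intervals $J$ which meet $E_n$ is at most $Ch_n^{1-3\eta}\tau_n^{1/2}$. So their number is at most $1+Ch_n^{1-3\eta}\tau_n^{1/2}/\tau_{n+1}$. The number of all the intervals $J$ is at most $1+\tau_n/\tau_{n+1}$, and $\int_JY_{n+1}^k\le\tau_{n+1}y_{n+1}^k$ for each of them. Consequently
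\[
y_n^k\le\Big[1+h_n^{2-2/a}+q_n^\gamma\big(h_n^{2-2/a}+Ch_n^{1-3\eta-1/a}\big)\Big]y_{n+1}^k\le(1+Ch_n^\eta)\,y_{n+1}^k.
\]
In the last step we used that the smallest exponent is
\[
1-3\eta-1/a-\gamma(a-1)=0.0018\ldots>\eta .
\]
Since $\sum_nh_n^\eta<\infty$, the numbers $y_n^k$ are bounded by a constant depending only on $K$. For $n\ge m$ we have $X_m\le h_n^{-\gamma}\sup_kY_n^k$, because $\prod_{j<n}q_j=h_0/h_n$. Monotone convergence gives \eqref{X1}.

Since $X_m\le h_m^{-\gamma}X_0$, it suffices to prove \eqref{X2} for $m=0$. If $h_n^2=\tau_{n+1}<|I|\le\tau_n$, then \eqref{X1} gives
\[
\int_IX_0\,dt\le Ch_n^{2/a-\gamma}\le C|I|^{1/a-\gamma/2}\le C|I|^\beta.
\]
If $\tau_0<|I|\le1$, cover $I$ by four subintervals of length at most $\tau_0$.
\end{proof}

\section{A priori estimates}

In this section we assume (H2) and take $W=\lambda w$ with $\lambda\ge1$. The quantities $R$, $E_n$ and $X_m$ always refer to $w$.

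We use the following theorem of Lions and Souganidis \cite[Theorem 1.5]{LS3}, proved earlier in \cite{GG} for quadratic $H$. {\it In one space dimension and under {\rm(H2)}, a bounded uniformly continuous pathwise solution of $dz=H(z_x)\circ dW$ on $[s,t]$ satisfies, in the viscosity sense,}
\begin{equation}\label{curv}
-\frac1{W_t-\min_{[s,t]}W}\le H''(z_x(t))\,z_{xx}(t)\le\frac1{\max_{[s,t]}W-W_t}.
\end{equation}
In particular $\|z_{xx}(t)\|\le(\kappa\lambda R(s,t))^{-1}$. Let $v=\cS_H(v_0,g,W)$ and take $z(s)=v(s)$. By Proposition \ref{ext}(a), for all $0\le s\le t\le T$ and $h>0$,
\begin{equation}\label{basic}
\omega_2(v(t),h)\le4\int_s^t\|g(r)\|\,dr+\frac{h^2}{\kappa\lambda R(s,t)}.
\end{equation}
In the next two propositions we assume that, for some $A\ge1$ and $m\ge0$,
\begin{equation}\label{gbound}
\|g(t)\|\le AX_m(t)\qquad\text{for almost every }t\in[0,T].
\end{equation}

\subsection{Flatness at good levels}

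\begin{prop}\label{flat}
Assume \eqref{gbound} and
\begin{equation}\label{mcond}
4C_1Ah_m^{0.4}+\kappa^{-1}h_m^\eta\le1.
\end{equation}
Then, for every $t\in[0,T]$, $v(t)$ is flat at every level $n\notin F_m(t)$.
\end{prop}

\begin{proof}
Let $n\ge m$, $t\notin E_n$ and $h_n^a\le h\le h_n$. Apply \eqref{basic} with $s=(t-\tau_n)^+$, and use \eqref{X1}:
\[
\omega_2(v(t),h)\le4C_1Ah_n^{2/a-\gamma}+\frac{h^2}{\kappa h_n^{1-2\eta}}
\le\big(4C_1Ah_n^{2/a-\gamma-a(1+\eta)}+\kappa^{-1}h_n^\eta\big)h^{1+\eta}.
\]
Since $2/a-\gamma-a(1+\eta)=0.459\ldots>0.4$, the bracket is at most $1$.
\end{proof}

\subsection{The slope at all times}

\begin{prop}\label{slope}
Assume \eqref{gbound}, and let $v_0$ be Lipschitz. Put $N=Ah_m^{-\gamma}$ and $\delta_0=(\lambda N)^{-1/(\beta+\theta)}\le1$. There is $C_2=C_2(K,\kappa)$ such that, for every $t\in[0,T]$,
\begin{equation}\label{slope1}
\Lip v(t)\le\one_{\{t\le\delta_0\}}\Lip v_0+C_2(N/\lambda)^{1/2}(t\wedge\delta_0)^{(\beta-\theta)/2}.
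\end{equation}
In particular,
\begin{equation}\label{slope2}
\Lip v(t)\le\Lip v_0+C_2N^{\theta/(\beta+\theta)}.
\end{equation}
\end{prop}

\begin{proof}
Let $\ell_j(t)=2^j\|v(t,\cdot+2^{-j})-v(t)\|$. Then $\ell_0=0$ by periodicity, and $\ell_j(t)\uparrow\Lip v(t)$ as $j\to\infty$. For $r\le t$ and $j\ge1$,
\begin{equation}\label{steps}
\ell_j(t)\le\ell_j(r)+2^{j+1}\int_r^t\|g\|,\qquad
\ell_j(r)\le\ell_{j-1}(r)+2^{j-1}\omega_2(v(r),2^{-j}).
\end{equation}
The first inequality is Proposition \ref{ext}(a) for $v$ and its translate. The second holds because an increment of step $2h$ is twice an increment of step $h$ plus a second difference. By \eqref{X2}, $\int_I\|g\|\le C_1N|I|^\beta$ when $|I|\le1$.

Set $\delta_j=4^{-j/(\beta+\theta)}\delta_0$. Then $\sum_{j\ge1}\delta_j<\delta_0$, and
\[
e_j:=(N/\lambda)^{1/2}\delta_j^{(\beta-\theta)/2}=2^jN\delta_j^\beta=\frac{2^{-j}}{\lambda\delta_j^\theta}.
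\]
Fix $t>0$, take any $J\ge1$ with $\delta_J\le t$, and put $t_J=t$. As long as $j\ge1$ and $t_j\ge\delta_j$, use \eqref{rough} to choose
\[
t_{j-1}\in[t_j-\delta_j,t_j]\qquad\text{with}\qquad R(t_j-\delta_j,t_{j-1})\ge c\,\delta_j^\theta .
\]
Applying \eqref{steps} with $r=t_{j-1}$, and \eqref{basic} on $[t_j-\delta_j,t_{j-1}]$, we obtain
\[
\ell_j(t_j)\le\ell_{j-1}(t_{j-1})+Ce_j.
\]
The procedure stops at an index $i<J$. If $i=0$, then $\ell_i(t_i)=0$. If $i\ge1$, then $t_i<\delta_i$. In this case $t<\sum_{j\ge i}\delta_j<\delta_0$, and \eqref{steps} with $r=0$ gives $\ell_i(t_i)\le\Lip v_0+Ce_i$. In both cases
\[
\ell_J(t)\le\one_{\{t\le\delta_0\}}\Lip v_0+C\sum_{j\ge i}e_j\le\one_{\{t\le\delta_0\}}\Lip v_0+Ce_{i+1}.
\]
Moreover $\delta_{i+1}\le t_{i+1}\le t$ and $\delta_{i+1}\le\delta_0$. Letting $J\to\infty$ proves \eqref{slope1}. Replacing $t\wedge\delta_0$ by $\delta_0$ and using $\lambda\ge1$ gives \eqref{slope2}.
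\end{proof}

\section{Construction of solutions}

\subsection{Uniformly convex Hamiltonians}

\begin{prop}\label{global}
Assume {\rm(A1), (A2), (H2)}. Let $w$ be admissible, $\lambda\ge1$, $W=\lambda w$ and $\Lip f_0\le\Lambda$. Then \eqref{main} has a solution on $[0,\infty)$ such that, for every $T$,
\begin{equation}\label{final}
\Lip f(t)\le\one_{\{t\le\lambda^{-1/2}\}}\Lip f_0+C\lambda^{-1/2}(t\wedge1)^{0.09},\qquad t\le T,
\end{equation}
where $C$ depends only on $K(T)$, $\kappa$, $\Lambda$ and $C_0$.
\end{prop}

\begin{proof}
{\it Step 1: choice of the constants.} Let $k\ge1$ be an integer, and let $C_1,C_2$ be the constants corresponding to $K=k$. We may take them nondecreasing in $k$. For $L\ge1$, put $A=C_0L$ and let $m$ be the least index satisfying \eqref{mcond}. By minimality and $h_m=h_{m-1}^a$, we have $h_m\ge cL^{-a/0.4}$ with $c=c(k,\kappa,C_0)>0$. Since $1+\gamma a/0.4<2.3$ and $2.3\,\theta/(\beta+\theta)<0.97$, it follows that
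\[
N=Ah_m^{-\gamma}\le CL^{2.3},\qquad N^{\theta/(\beta+\theta)}\le CL^{0.97}.
\]
Hence every sufficiently large $L$ satisfies
\begin{equation}\label{close}
\Lambda+C_2N^{\theta/(\beta+\theta)}\le L.
\end{equation}
Choose such numbers $L_k$, nondecreasing in $k$. The corresponding indices $m_k$ are nondecreasing too. Define
\[
M(t):=C_0L_{K(t)}X_{m_{K(t)}}(t).
\]
This function is locally integrable by Proposition \ref{weight}, and $M(t)$ depends only on $w|_{[0,t]}$.

\smallskip
{\it Step 2: the bound $M$ reproduces itself.} Let $g$ be any forcing with $\|g(r)\|\le M(r)$ almost everywhere, and let $v=\cS_H(f_0,g,W)$. Fix $t$ and put $k=K(t)$. On $[0,t]$, condition \eqref{gbound} holds with $A=C_0L_k$ and $m=m_k$. By \eqref{slope2} and \eqref{close}, $\Lip v(t)\le L_k$. By Proposition \ref{flat}, $v(t)$ is flat at all levels outside $F_{m_k}(t)$. If $M(t)<\infty$, this set is finite, and (A2) and \eqref{zyg} give
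\begin{equation}\label{invar}
\|\cA(v(t))\|\le M(t),\qquad[v_x(t)]_\eta\le C_t,
\end{equation}
where $C_t<\infty$ does not depend on $g$. Since $\delta_0\le\lambda^{-1/2}$, \eqref{slope1} shows that $v$ satisfies \eqref{final}.

We also need continuity in time. Compare $v$ on $[s,t]$ with the unforced solution starting from $v(s)$, and compare the latter with the solution for the zero path. Proposition \ref{ext}(a),(b), together with \eqref{W1} and \eqref{X2}, gives
\begin{equation}\label{time}
\|v(t)-v(s)\|\le\int_s^tM\,dr+C\osc_{[s,t]}W\le C(t-s)^{0.49}
\end{equation}
for $s\le t\le T$ with $t-s\le1$. The last constant is independent of $g$, and depends on $w$ only through $K(T)$.

\smallskip
{\it Step 3: approximation.} Let $\Pi_M(z)=\max\{-M,\min\{z,M\}\}$, let $\chi_j$ be a standard mollifier at scale $1/j$, and put $[t]_j=2^{-j}\lfloor2^jt\rfloor$. The relations
\begin{equation}\label{scheme}
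f_j=\cS_H(f_0,g_j,W),\qquad g_j(t)=\Pi_{M(t)}\,\cA\big(\chi_j*f_j([t]_j)\big)
\end{equation}
determine $f_j$ successively on the intervals $[i2^{-j},(i+1)2^{-j}]$. Step 2 applies to every $f_j$. By the Arzel\`a--Ascoli theorem, the sequence $(f_j)$ is relatively compact for locally uniform convergence. We show that {\it every} cluster point $f$ is a solution.

Pass to a subsequence converging to $f$, and fix $t$ with $M(t)<\infty$. By \eqref{invar}, $f_j(t)$ is bounded in $C^{1,\eta}$. By \eqref{time},
\[
\big\|\chi_j*\big(f_j([t]_j)-f_j(t)\big)\big\|_{C^2}\le Cj^22^{-0.49j}\longrightarrow0.
\]
Thus $\chi_j*f_j([t]_j)\to f(t)$ in $C^{1,\eta/2}$. By (A1), $g_j(t)$ converges uniformly to $g(t):=\Pi_{M(t)}\cA(f(t))$. Since $\|g_j\|\le M$, the convergence holds in $L^1(0,T;C(\T))$ for every $T$. Hence $f=\cS_H(f_0,g,W)$.

Step 2 now applies to $f$ itself. It gives \eqref{final}, and it gives $\|\cA(f(t))\|\le M(t)$ for almost every $t$. So the truncation has no effect, and $g=\cA(f)$.
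\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We work on the set $\Omega_0$ of Lemma \ref{BM}. Proposition \ref{global} with $w=\sigma B$ and $\lambda=1$ gives the global solution in (ii).

Assume now only (H1). For each integer $L\ge1$, fix a Hamiltonian $H_L$ which satisfies (H2) and equals $H$ on $[-L-1,L+1]$. By Proposition \ref{ext}(c), a solution for $H_L$ is a solution for $H$ as long as its slope is at most $L$.

Start with $t_0=0$, and suppose that $f$ has been constructed up to time $t_i$. Let $L$ be the least integer with $\Lip f(t_i)\le L-1$. Apply Proposition \ref{global} to $H_L$, the initial value $f(t_i)$, the bound $\Lambda=L-1$, and the path $w=\sigma B$ shifted by $t_i$. By \eqref{final}, the slope of the resulting solution is at most $L$ during a time $\delta\in(0,1]$. For fixed $H$ and $\cA$, this time depends only on $L$ and $K(t_i+1)$. This extends $f$ to $t_{i+1}=t_i+\delta$. Put $T^*=\lim t_i$. If $T^*<\infty$, the integers $K(t_i+1)$ are bounded, so the sequence $\Lip f(t_i)$ must be unbounded.

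For the regularity, let $t\in(t_i,t_{i+1})$ be a Lebesgue point of $\|\cA(f(\cdot))\|$ at which \eqref{W3} holds. Almost every $t<T^*$ is of this kind. Apply \eqref{basic} for $H_L$ with $t-s=h^{4/3}$. For every $\varepsilon>0$ and all small $h$ we get
\[
\omega_2(f(t),h)\le Ch^{4/3}+Ch^{4(1-\varepsilon)/3}.
\]
By \eqref{zyg}, $f(t)\in C^{1,\alpha}$ for all $\alpha<1/3$. The same argument applies to the solution in (ii).

For (iii), take an integer $L\ge\Lambda+1$. Apply Proposition \ref{global} to $H_L$, with $w=\operatorname{sgn}(\sigma)B$ and $\lambda=|\sigma|\ge1$. The constant $C\ge1$ in \eqref{final} does not depend on $\sigma$. If $|\sigma|\ge C^2$, the slope is at most $L$ on $[0,T]$. Hence $f$ is a solution for $H$ on $[0,T]$, and \eqref{final} is the asserted bound. We continue it beyond $T$ as above. \qed

\subsection{Proof of Theorem \ref{thm2}}

Assume first (H2), and take $w=\sigma B$, $\lambda=1$. The process $M$ is progressively measurable, and $\cS_H$ is continuous and non-anticipating. So the functions $f_j=f_j(B)$ in \eqref{scheme} are continuous processes adapted to $B$. On the event $\{K(T)\le k\}$ they all lie in one compact subset of $C([0,T]\times\T)$, by Step 2 above. Therefore the laws $Q_j$ of $(B,f_j)$ are tight on $C([0,\infty))\times C([0,\infty)\times\T)$. Let $Q$ be the weak limit of a subsequence, and denote the coordinates again by $(B,f)$.

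Under each $Q_j$, the process $B_{t+\cdot}-B_t$ is a Brownian motion independent of $(B,f)|_{[0,t]}$. This property passes to weak limits. Thus under $Q$, $B$ is a Brownian motion for the usual augmentation of the filtration generated by $(B,f)$.

Let $d$ be a bounded metric for locally uniform convergence, and put
\[
D_J(B,f):=\inf_{j\ge J}d(f,f_j(B)).
\]
This function is bounded, measurable in $B$ and continuous in $f$. When the first marginals are all equal, weak convergence implies convergence of the integrals of such functions \cite{JM}. Since $\int D_J\,dQ_j=0$ for $j\ge J$, we get $D_J=0$ for all $J$, $Q$-almost surely. In other words, $f$ is a cluster point of $(f_j(B))$. By Step 3 above, it is a global solution satisfying \eqref{final}.

Under (H1), apply this to $H_L$ with $L\ge\Lip f_0+1$, and let $\tau=\inf\{t:\Lip f(t)>L\}$. This is the entrance time into an open subset of $C(\T)$, hence a stopping time. It is positive by \eqref{final}. By Proposition \ref{ext}(c), $f$ solves the equation with Hamiltonian $H$ on $[0,\tau)$. \qed

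\section{Application to Hele-Shaw and Muskat flows}

It remains to check (A1)--(A2) for the two operators. At a level which is not flat we use the square root bound for harmonic measure, as Kesten \cite{Ke} did for diffusion limited aggregation. Across any block of consecutive flat levels we lose only a constant factor. In the next two proofs, the constants in the verification of (A2) are absolute.

\begin{prop}
The operator $\cA_{HS}$ satisfies {\rm(A1)} and {\rm(A2)}.
\end{prop}

\begin{proof}
Let $\phi_j\to\phi$ in $C^{1,\alpha}$. By the maximum principle, $|u_{\phi_j}-y|\le\|\phi_j\|$. By the boundary Schauder estimates \cite[Section 8.11]{GT}, the functions $u_{\phi_j}(x,y+\phi_j(x))$ are bounded in $C^{1,\alpha}(\T\times[0,b])$ for every $b$. By uniqueness for \eqref{harm}, they converge locally in $C^1$, up to the boundary, to $u_\phi(x,y+\phi(x))$. This proves (A1).

Let $\phi$, $L$, $F$ be as in (A2). Extend $u=u_\phi$ by zero below the graph, so that it is nonnegative and subharmonic on $\R^2$. For a point $z_0$ of the graph, let $S(r)$ be the maximum of $u$ on the closed disc of center $z_0$ and radius $r$.

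\smallskip
{\it Step 1: arbitrary scales.} The function $u$ vanishes on the vertical ray below $z_0$. Comparison with the harmonic measure of the circle in a slit disc gives
\begin{equation}\label{slit}
S(r)\le C(r/\rho)^{1/2}S(\rho),\qquad0<r\le\rho.
\end{equation}

{\it Step 2: the unit scale.} Let $y^*=\max\phi$ and $b=\max_xu(x,y^*)$. By the maximum principle, $u\le b+(y-y^*)^+$ on $\R^2$. Apply \eqref{slit} at a highest point of the graph, with $r=1$. By periodicity, $b\le C\rho^{-1/2}(b+\rho)$ for $\rho\ge1$. Taking $\rho$ large gives $b\le C$. Thus $S(1/2)\le C$ for every $z_0$.

\smallskip
{\it Step 3: flat scales.} Suppose that $0<r\le\rho\le1/2$ and that $\omega_2(\phi,h)\le h^{1+\eta}$ for $h\in[r,\rho]$. We claim that
\begin{equation}\label{lin}
S(r)\le C(r/\rho)S(\rho).
\end{equation}
Since $S$ is nondecreasing, it suffices to treat $\rho\le c$ and $r\le c\rho$, where $c$ is a small absolute constant. Move the origin to $z_0$.

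For $h\in[r,\rho]$, let $l_h$ be the affine function which agrees with $\phi$ at $\pm h$. Then $|\phi-l_h|\le h^{1+\eta}$ on $[-h,h]$. Indeed, at a point $x$ where $|\phi-l_h|$ is largest, the second difference of step $h-|x|$ is at least as large in absolute value. It follows that the slopes of $l_h$ and $l_{h'}$ differ by at most $Ch^\eta$ when $h\le h'\le\min\{2h,\rho\}$. Let $p$ be the slope of $l_r$. Summing over dyadic scales and using $\phi(0)=0$, we get
\[
|\phi(x)-px|\le C\max\{|x|,r\}^{1+\eta},\qquad|x|\le\rho.
\]
Use orthonormal coordinates $z=(\xi,\zeta)$ with $\zeta=(y-px)/\sqrt{1+p^2}$. If $|z|\le\rho$ and $u(z)>0$, then
\[
\zeta>-C(r+|z|^{1+\eta})\ge-C\big(r+2|\xi|^{1+\eta}+2\rho^\eta|\zeta|\big).
\]
For small $c$ this implies $\zeta>-C'(r+|\xi|^{1+\eta})$, with $C'=4C$. Consider
\[
\tilde u(\xi,\zeta):=u(\rho\xi,\rho\zeta-C'r)/S(\rho)
\]
in the disc $D=\{|z|<1/2\}$. For small $c$, this function is subharmonic, is at most $1$, and vanishes outside the fixed $C^{1,\eta}$ domain $U=\{\zeta>-C'|\xi|^{1+\eta}\}$. So it is bounded by the harmonic measure of $\partial D$ in $U\cap D$. The latter is at most $C|z|$, by the boundary Schauder estimate at the origin. The original disc of radius $r$ corresponds to a subset of $\{|z|\le(1+C')r/\rho\}$, and \eqref{lin} follows.

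\smallskip
{\it Step 4: conclusion.} For small $r$, divide $[r,1/2]$ into the intervals $[h_{n+1},h_n]$ with $n\in F$, and at most $\#F+1$ intervals to which Step 3 applies. Steps 1--3 give
\[
\frac{S(r)}r\le C^2\prod_{n\in F}C^2q_n^{1/2}
\le C^2\prod_{n\ge0}\max\{1,C^2q_n^{1/2-\gamma}\}\prod_{n\in F}q_n^\gamma .
\]
The product over all $n$ is finite, since $\gamma>1/2$ and $q_n\to\infty$. Finally, $|\nabla u(z_0)|\le\liminf_{r\to0}S(r)/r$ and $\sqrt{1+(\phi')^2}\le2L$. This proves (A2).
\end{proof}

\begin{prop}
The operator $\cA_M$ satisfies {\rm(A1)} and {\rm(A2)}.
\end{prop}

\begin{proof}
For $|x-y|\le1/2$, the integrand is at most $C|\phi'(x)-\phi'(y)|/|x-y|$ in absolute value. On bounded subsets of $C^{1,\alpha}$, the region $|x-y|<\varepsilon$ therefore contributes $O(\varepsilon^\alpha)$. The remaining integral is continuous from $C^1$ to $C$. This proves (A1).

For (A2), let $n=1+\max F$, with $n=0$ if $F$ is empty. We have $\omega_2(\phi,h)\le h^{1+\eta}$ for $h\le h_n$, and $\omega_2(\phi,h)\le2Lh$ for all $h$. By \eqref{zyg}, $[\phi']_\eta\le CLh_n^{-\eta}$. Hence
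\[
\|\cA_M(\phi)\|\le CL\int_0^{1/2}\min\{1,(z/h_n)^\eta\}\frac{dz}z\le CL\log(1/h_n).
\]
For $n=0$ this is the required bound. For $n\ge1$ we have $n-1\in F$ and $\log(1/h_n)=\frac a{a-1}\log q_{n-1}\le Cq_{n-1}^\gamma$.
\end{proof}

Theorems \ref{thm1} and \ref{thm2} thus apply to both problems. We end by checking that existence is due to the noise and not to the choice of Definition \ref{sol}. The argument is the classical reduction to an obstacle problem (cf.\ \cite{DF}).

\begin{prop}\label{nonex}
Let $\cA=\cA_{HS}$ and $W=0$. If \eqref{main} has a solution on $[0,T]$ for some $T>0$, then $f_0$ is real analytic.
\end{prop}

\begin{proof}
By Hopf's lemma in $C^{1,\alpha}$ domains, $\cA_{HS}(f(t))>0$ for almost every $t$. So $t\mapsto f(t,x)$ is absolutely continuous and strictly increasing. Extend $u_{f(t)}$ by zero as before. For $\psi\in C_c^\infty(\R^2)$ and almost every $t$, Green's formula gives
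\[
\int_{\R^2}u_{f(t)}\Delta\psi=\int_\R\psi(x,f(t,x))\,\cA_{HS}(f(t))(x)\,dx.
\]
Integrate in $t$ and substitute $y=f(t,x)$. The function $V=\int_0^Tu_{f(t)}\,dt\ge0$ then satisfies
\[
\Delta V=\one_{\{f_0(x)<y<f(T,x)\}},\qquad\{V>0\}=\{y>f_0(x)\}.
\]
Near the graph of $f_0$, it therefore solves the obstacle problem $\Delta V=\one_{\{V>0\}}$. By the theorems of Caffarelli \cite{Ca} and Kinderlehrer--Nirenberg \cite{KN}, the free boundary of such a solution is real analytic near each point where $\{V=0\}$ has positive density. As $f_0$ is Lipschitz, every point of its graph has this property, and no tangent is vertical. Hence $f_0$ is real analytic.
\end{proof}

\end{document}
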